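\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\W}{\mathrm{W}^*}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Maximal amenability of polynomial subalgebras]{Maximal amenability of polynomial subalgebras in $q$-Gaussian factors}
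\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $x$ be a tuple with Lipschitz conjugate variables, for instance a $q$-Gaussian family with any $q\in(-1,1)$. We prove that every non-composite self-adjoint polynomial in $x$ generates a maximal amenable subalgebra, which contains every amenable subalgebra that it meets diffusely. Thus the Peterson--Thom uniqueness property holds for all polynomials, and the generator MASA of a $q$-Gaussian factor is maximal amenable for all $q$. The proof combines a Cotlar inequality for the free difference quotient with factorization in the free algebra.
\end{abstract}

\maketitle

\section{Introduction}

For a real Hilbert space $H$ and $q\in(-1,1)$, the $q$-Gaussian algebra $\Gamma_q(H)$ of \cite{BS91,BKS97} is generated by the operators $x(h)=\ell(h)+\ell(h)^*$ on the $q$-Fock space, where
\[
\ell(h)^*\ell(k)=\ip{h,k}1+q\,\ell(k)\ell(h)^*.
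\]
It is a free group factor when $q=0$ and $\dim H\ge 2$, and several properties of that case are now known for every $q$. These include factoriality \cite{Ric05}, non-amenability \cite{Nou04} and strong solidity \cite{Avs11}; see also \cite{Iso26} for a boundary approach to rigidity in the non-tracial setting. Amrutam, Jekel and Wasilewski \cite{AJW26} recently proved that the underlying $\mathrm{C}^*$-algebra is simple with a unique trace, and Klisse and Pagliero \cite{KP26} strengthened this to selflessness.

Much less is known about maximal amenable subalgebras. In the free group factors, Popa \cite{Pop83} proved that the generator MASA is maximal amenable, and the radial MASA was treated in \cite{CFRW10}. Both contain every amenable subalgebra that they meet diffusely \cite{Hou15,Wen16}. Peterson and Thom \cite{PT11} conjectured that each diffuse amenable subalgebra of a free group factor has a unique maximal amenable extension. This was proved by random matrix methods \cite{Hay22,BC22,BoC23}, which do not identify the extension. The conclusion passes to $q$-Gaussian factors when $|q|$ is small in terms of $\dim H$, by \cite{GS14}. However, $\Gamma_q(H)$ is not always a free group factor \cite{Cas23}. The best result we know that is uniform in the dimension is due to Parekh, Shimada and Wen \cite{PSW18}: the generator MASA is maximal amenable for $|q|<1/9$.

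We remove the restriction on $q$, and we replace the generator by an arbitrary polynomial. The main argument does not use the Fock space. Its only hypothesis is the one from which a spectral gap is derived in \cite{AJW26}. All subalgebras below are unital.

\begin{definition}[{\cite{Voi98,Dab14}}]
Let $(M,\tau)$ be a tracial von Neumann algebra generated by self-adjoint elements $x=(x_1,\dots,x_d)$, with free difference quotients $\partial_j$. The tuple has \emph{Lipschitz conjugate variables} if the vectors $\xi_j=\partial_j^*(1\otimes1)$ exist, lie in the domain of each closure $\overline\partial_k$, and satisfy $\overline\partial_k\xi_j\in M\overline\otimes M^{\mathrm{op}}$.
\end{definition}

Such a tuple satisfies no polynomial relation \cite{MSW17}, so $\cA=\C\ip{x_1,\dots,x_d}\subseteq M$ is a free algebra.

\begin{definition}
A non-constant $g\in\cA$ is \emph{non-composite} if it is not of the form $p(h)$ with $h\in\cA$ and $p$ a one-variable polynomial of degree at least $2$.
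\end{definition}

Examples are $x_1$, $x_1x_2+x_2x_1$, $i[x_1,x_2]$, and $x_1^2+\dots+x_d^2$ for $d\ge2$. By Bergman's theorem \cite{Ber69}, the centralizer in $\cA$ of a non-constant $b$ has the form $\C[g]$, and such a $g$ is necessarily non-composite. If $b=b^*$, then the centralizer is closed under adjoints, so we may take $g=g^*$. We call this $g$ a \emph{root} of $b$.

\begin{definition}
A von Neumann subalgebra $B\subseteq M$ \emph{absorbs amenability} if it contains every amenable von Neumann subalgebra $Q\subseteq M$ for which $Q\cap B$ is diffuse.
\end{definition}

\begin{introtheorem}\label{thm: polynomials}
Let $(M,\tau)$ be generated by a tuple $x$ with Lipschitz conjugate variables, and let $g$ be a non-composite self-adjoint polynomial in $x$. Then $\W(g)$ absorbs amenability, and in particular it is maximal amenable.

Consequently, every non-constant self-adjoint polynomial $b$ lies in a unique maximal amenable subalgebra of $M$, namely the one generated by a root of $b$.
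\end{introtheorem}

This is the exact analog of the fact that a non-trivial element of a free group lies in a unique maximal amenable subgroup, generated by its root. It also gives a Tits alternative: \emph{self-adjoint polynomials in $x$ either commute or generate a non-amenable von Neumann algebra.} No approximation property, exactness or matrix model is assumed for $M$.

The proof follows the picture of a group acting on a tree. The operators $L_j=(\tau\otimes\id)\partial_j$ are bounded; for semicircular variables they delete the first letter of a word. Averaging $L_j$ over an amenable algebra $Q$ gives an operator $\widetilde L_j$, and $L_j-\widetilde L_j$ plays the role of a ray towards an end fixed by $Q$. A Cotlar inequality confines this ray to a finitely generated $\W(g)$-module, the ``axis'' of $g$. The averages of $L_j$ along $e^{isg}$ for $s>0$ and $s<0$ differ, which shows that the ray is not compact. This forces $Q$ to be of type I, and an algebraic computation identifies the stabilizer of the axis with $\W(g)$.

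Several ingredients have precedents. Invariant states were used to prove maximal amenability by Boutonnet and Carderi \cite{BC15} and by Ozawa \cite{Oza15}. The identity behind our inequality is modeled on the free Cotlar identity of Mei and Ricard \cite{MR17}. The comparison of the two averages is the commutator method of scattering theory \cite{Kat68}, and dual systems were applied to the spectra of polynomials in \cite{CS16}. Differentiating a hypothetical relation, as we do in Lemma \ref{lem: annihilator}, is a technique from \cite{MSW17}.

To allow infinitely many generators, we need a second absorption theorem, which has a short proof on the Fock space.

\begin{introtheorem}\label{thm: subspaces}
For every $q\in(-1,1)$ and every closed subspace $K$ of a real Hilbert space $H$, the subalgebra $\Gamma_q(K)\subseteq\Gamma_q(H)$ absorbs amenability.
\end{introtheorem}

\begin{introtheorem}\label{thm: q-Gaussian}
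Let $q\in(-1,1)$, and let $(x_j)$ be a finite or infinite $q$-Gaussian family. Every non-composite self-adjoint polynomial in the $x_j$ generates a maximal amenable subalgebra of the $q$-Gaussian von Neumann algebra, and this subalgebra absorbs amenability. In particular, this holds for the generator MASA.
\end{introtheorem}

\begin{proof}
The polynomial $g$ involves only $x_1,\dots,x_d$ for some finite $d$. Let $Q$ be amenable with $Q\cap\W(g)$ diffuse. Theorem \ref{thm: subspaces} gives $Q\subseteq\W(x_1,\dots,x_d)$. This tuple has Lipschitz conjugate variables by Miyagawa and Speicher \cite[Theorem 1.1]{MS23}, so $Q\subseteq\W(g)$ by Theorem \ref{thm: polynomials}.
\end{proof}

\begin{remark}
Theorem \ref{thm: polynomials} also applies to finite mixed $q$-Gaussian families with $|q_{ij}|<1$, by \cite[Remark 5.4]{MS23}. It applies as well to every bounded solution of the Schwinger--Dyson equation for a polynomial potential, convex or not, since the conjugate variables are then polynomials. We do not prove the Peterson--Thom property for \emph{arbitrary} diffuse amenable subalgebras of $\Gamma_q(H)$. Our argument needs $\partial_jg$ to have finite rank.
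\end{remark}

The Cotlar inequality is established in \S\ref{sec: Cotlar}. Theorem \ref{thm: polynomials} is proved in \S\ref{sec: polynomials}, and Theorem \ref{thm: subspaces} in \S\ref{sec: subspaces}.

\section{A Cotlar inequality for the free difference quotient}\label{sec: Cotlar}

In this section and the next, $x$ has Lipschitz conjugate variables. We write $L^2=L^2(M,\tau)$, with inner product linear in the first variable, and $M_1$ for the unit ball of $M$. Left and right multiplication on $L^2$ are denoted by $\lambda$ and $\rho$. For $v\in\cA$, put
\[
L_jv=(\tau\otimes\id)\partial_jv,\qquad R_jv=(\id\otimes\tau)\partial_jv=(L_jv^*)^*.
\]
Mai's estimate $\norm{\partial_j^*(v\otimes1)}_2\le\norm{\overline\partial_j\xi_j}^{1/2}\norm{v}_2$ (see \cite[Corollary V.5.6]{Mai17} or \cite[\S3]{AJW26}) says that $R_j$, and hence $L_j$, is bounded on $L^2$. Voiculescu's formula $\partial_j^*(1\otimes v)=\xi_jv-L_jv$ then shows that $\xi_j\in M$ and
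\[
L_j+L_j^*=\lambda(\xi_j).
\]
For the rest of this section we fix $j$ and drop it from the notation. Writing $\partial c=\sum c_{(1)}\otimes c_{(2)}$, the Leibniz rule gives
\begin{equation}\label{eq: Leibniz}
L(vc)-(Lv)c=\sum\tau(vc_{(1)})\,c_{(2)}\qquad(v\in L^2,\ c\in\cA).
\end{equation}

\begin{lemma}\label{lem: Cotlar}
Let $a,w\in\cA$ and $T=L\lambda(a)-\lambda(w)$. There is a compact operator $\kappa$ from $L^2$ to a Hilbert space such that, for all $y\in M$ and $v,v'\in M_1$,
\[
|\ip{y\,T^*v,T^*v'}|\le\big(\norm{L}\norm{a}+\norm{w}_2\big)\big(\norm{Ty}_2+2\norm{Ty^*}_2\big)+\norm{\kappa y}.
\]
\end{lemma}

\begin{proof}
For $z\in\cA$, consider the bounded operator $\Theta(z)=L\lambda(z)-\lambda(Lz)$. By \eqref{eq: Leibniz} and closure, $\Theta(z)v=(\tau\otimes\id)(z\cdot\overline\partial v)$ for $v$ in the domain of $\overline\partial$. Also by \eqref{eq: Leibniz},
\begin{equation}\label{eq: theta c}
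\Theta(z)\lambda(c)=\Theta(zc)+\sum\tau(zc_{(1)})\lambda(c_{(2)})\qquad(c\in\cA).
\end{equation}
For $v\in\cA$, coassociativity gives $\partial Lv=(L\otimes\id)\partial v$. Hence $L^*v=\xi v-Lv$ lies in the domain of $\overline\partial$, and
\[
\overline\partial(L^*v)=\overline\partial\xi\cdot v+(L^*\otimes\id)\partial v.
\]
Since $\tau(z\,L^*v_{(1)})=\tau((Rz)v_{(1)})$, we obtain
\begin{equation}\label{eq: theta L}
\Theta(z)L^*=\Theta(Rz)+\lambda(kz),\qquad kz:=(\tau\otimes\id)(z\cdot\overline\partial\xi).
\end{equation}
The map $k$ is a Hilbert--Schmidt operator on $L^2$.

Call a linear map $N\colon\cA\to B(L^2)$ \emph{negligible} if $|\ip{N(y)v,v'}|\le\norm{\kappa y}$ for some compact $\kappa$ and all $v,v'\in M_1$. Write $\equiv$ for equality modulo negligible maps of $y$. Finite rank maps that are continuous for $\norm{\cdot}_2$ are negligible, and so is $y\mapsto\lambda(k(aya^*))$.

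For $y\in\cA$, put $y'=(Ty^*)^*=R(ya^*)-yw^*$. The map $z\mapsto R(az)-aRz$ has finite rank, by the mirror image of \eqref{eq: Leibniz}. Thus \eqref{eq: theta c} and \eqref{eq: theta L} give
\[
\Theta(ay)T^*\equiv\Theta(aya^*)L^*-\Theta(ayw^*)\equiv\Theta\big(R(aya^*)-ayw^*\big)\equiv\Theta(ay').
\]
Now apply the identity $T\lambda(z)=\lambda(Tz)+\Theta(az)$ with $z=y$ and with $z=y'$. This yields the Cotlar identity
\[
T\lambda(y)T^*\equiv\lambda(Ty)T^*+T\lambda(y')-\lambda(Ty').
\]
Paired with $v,v'\in M_1$, the three terms on the right become
\[
\tau\big(v'^*(Ty)(T^*v)\big),\qquad\ip{y'v,T^*v'},\qquad-\ip{y',T^*(v'v^*)}.
\]
On $M_1$ we have $\norm{T^*v}_2\le\norm{L}\norm{a}+\norm{w}_2$. The inequality follows for $y\in\cA$, and then for $y\in M$ by Kaplansky density.
\end{proof}

Let $\cC$ be the weakly closed convex hull of the operators $\rho(u)^*L\rho(u)$, where $u$ ranges over the unitaries of $M$. We write $\cC_j$ when the index matters.

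\begin{corollary}\label{cor: L4}
There is a constant $C$ such that every $\widetilde L\in\cC$ satisfies $\widetilde L+\widetilde L^*=\lambda(\xi)$ and $\|\widetilde Lv\|_4\le C\norm{v}$ for $v\in M$. Moreover, if $u\in M$ and $v_n\in M_1$ tends weakly to $0$, then
\begin{equation}\label{eq: asymptotic commutation}
\norm{L(v_nu)-(Lv_n)u}_2\to0.
\end{equation}
\end{corollary}

\begin{proof}
Lemma \ref{lem: Cotlar} with $T=L$ gives $|\tau(y(L^*v)(L^*v)^*)|\le C'\norm{y}_2$ for $v\in M_1$. So $L^*$, and hence $L$, is bounded from $M$ to $L^4$. This bound and the identity $L+L^*=\lambda(\xi)$ both pass to $\cC$. For $u\in\cA$, \eqref{eq: asymptotic commutation} follows from \eqref{eq: Leibniz}. For general $u$, approximate in $L^4$.
\end{proof}

The next proposition shows that the behavior of $L$ along the powers of one unitary constrains all averages of $L$ that are invariant under that unitary.

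\begin{proposition}\label{prop: averaging}
Let $y\in M$ be a Haar unitary, $a\in M$ and $w\in L^2$. Suppose that $\norm{L(ay^n)-wy^n}_2\to0$ as $|n|\to\infty$. Then $\widetilde La=w$ for every $\widetilde L\in\cC$ that commutes with $\rho(y)$.
\end{proposition}

\begin{proof}
For $v\in M$, put $Tv=L(av)-wv$ and $T^\dagger v=a^*L^*v-w^*v$, so that $\ip{Tv,v'}=\ip{v,T^\dagger v'}$. We claim that
\[
\delta_n:=\sup_{v,v'\in M_1}|\ip{y^nT^\dagger v,T^\dagger v'}|\longrightarrow0\qquad\text{as }|n|\to\infty.
\]
Choose $a',w'\in\cA$ with $\norm{a'}\le\norm a$, $\norm{a-a'}_4<\varepsilon$ and $\norm{w-w'}_2<\varepsilon$. By Corollary \ref{cor: L4}, replacing $(a,w)$ by $(a',w')$ changes $Tv$ and $T^\dagger v$ by $O(\varepsilon)$ in $L^2$, uniformly on $M_1$. Since $y^n\to0$ weakly, Lemma \ref{lem: Cotlar} gives $\limsup\delta_n=O(\varepsilon)$, which proves the claim.

Fix $c\in M_1$, and consider the weakly continuous affine function
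\[
\phi_N(X)=\frac1N\sum_{k=1}^N\ip{X(ay^k)-wy^k,cy^k}\qquad(X\in\cC).
\]
For a unitary $u\in M$,
\[
\big|\phi_N(\rho(u)^*L\rho(u))\big|=\Big|\Big\langle u,\frac1N\sum_{k=1}^Ny^{-k}T^\dagger(cy^ku)\Big\rangle\Big|\le\Big(\frac1{N^2}\sum_{k,l=1}^N\delta_{l-k}\Big)^{1/2}.
\]
Thus $\phi_N\to0$ uniformly on $\cC$. But $\phi_N(\widetilde L)=\ip{\widetilde La-w,c}$ for every $N$.
\end{proof}

\section{Proof of Theorem \ref{thm: polynomials} on polynomial subalgebras}\label{sec: polynomials}

Fix a non-composite $g=g^*\in\cA$ of degree $m$. Let $B=\W(g)$, and let $\mu$ be the distribution of $g$. We use the following two published results.

\begin{theorem}[{Vol\v{c}i\v{c} \cite{Vol20}}]\label{thm: Bertini}
If $g$ is non-composite, then $g-t$ is irreducible in $\cA$ for all but finitely many $t\in\C$.
\end{theorem}

\begin{theorem}[{Mai, Speicher and Yin \cite{MSY23}}]\label{thm: MSY}
Suppose that $x$ has conjugate variables. If an $n\times n$ matrix over $\cA$ is not invertible over the algebra of operators affiliated with $M$, then it is the product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix over $\cA$.
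\end{theorem}

The case $n=1$ shows that non-constant self-adjoint polynomials have no eigenvalues. In particular, $\mu$ has no atoms and $B$ is diffuse.

We also need a purely algebraic lemma, based on Cohn's Euclidean algorithm in the free algebra \cite[Chapter 2]{Coh06}.

\begin{lemma}\label{lem: Euclid}
Let $p\in\cA$ be irreducible and $s\in\C$. If $\deg h<\deg p$ and $(p-s)h\in\cA p$, then $h$ is a scalar.
\end{lemma}

\begin{proof}
We first recall the division step. If $c'r=r'c\neq0$ and $\deg c\ge\deg r$, then the leading homogeneous part of $c$ is a left multiple of that of $r$. Subtracting and repeating gives $c=\theta r+r_1$ with $\deg r_1<\deg r$, and then $(c'-r'\theta)r=r'r_1$.

Assume $h\ne0$, and write $(p-s)h=h'p$. Start from $r_0=p$, $r_1=h$, $r_0'=p-s$ and $r_1'=h'$. Repeated division gives
\[
r_{i-1}=\theta_ir_i+r_{i+1},\qquad r'_{i-1}=r'_i\theta_i+r'_{i+1}\qquad(1\le i\le n),
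\]
where $\deg r_i=\deg r_i'$ strictly decreases, $r_n\neq0$, and $r_{n+1}=r'_{n+1}=0$. The polynomial $r_n$ is a right factor of $p$ of smaller degree. Hence $r_n$ and $r_n'$ are nonzero scalars, and in particular
\begin{equation}\label{eq: comaximal}
1\in\cA h+\cA p.
\end{equation}
The leading coefficient for the degree-lexicographic order is multiplicative, and $r_0$ and $r_0'$ have the same leading coefficient. Therefore $r_n=r_n'$. The constant terms of the $r_i$ and of the $r_i'$ now satisfy the same backward recursion with the same initial values. So $r_0$ and $r_0'$ have the same constant term, that is, $s=0$.

There is a tuple of matrices $X$ with $\ker p(X)\ne0$. For instance, compress the action of $x$ on $\cA/\cA p$, by any linear projection, to the image of the polynomials of degree at most $\deg p$; the class of $1$ is then a null vector. Since $ph=h'p$, the matrix $h(X)$ preserves $\ker p(X)$, and so it has an eigenvalue $\nu$ there. We also have $p(h-\nu)\in\cA p$. If $h\neq\nu$, then \eqref{eq: comaximal} holds with $h-\nu$ in place of $h$. This is impossible, because $h(X)-\nu$ and $p(X)$ have a common null vector.
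\end{proof}

We now diagonalize $\rho(g)$, writing $L^2=\int^\oplus H_t\,d\mu(t)$ and $[v]_t\in H_t$ for the fibers of a vector $v$. Identifying $B$ with $L^\infty(\mu)$, we have
\[
\ip{[v]_t,[v']_t}=E_B(v'^*v)(t),\qquad[v\beta]_t=\beta(t)[v]_t\quad(\beta\in B).
\]
Operators commuting with $\rho(B)$ are decomposable. So for almost every $t$, the $*$-algebra $\cA$ acts on $H_t$ from the left, $[h]_t=h[1]_t$ for $h\in\cA$, and $[1]_t$ is a unit vector with $g[1]_t=t[1]_t$.

Write $\partial_jg=\sum_ra_{j,r}\otimes a'_{j,r}$, where for each $j$ the $a'_{j,r}$ are distinct monomials. All $a_{j,r}$ and $a'_{j,r}$ have degree less than $m$. Put $U_s=\rho(e^{isg})$, and define
\[
L^{\pm}_{j,\varepsilon}=\varepsilon\int_0^\infty e^{-\varepsilon s}\,U_{\pm s}^*L_jU_{\pm s}\,ds\in\cC_j.
\]
By \eqref{eq: Leibniz}, $[L_j,\rho(g)]v=\sum_r\tau(va_{j,r})a'_{j,r}$. Integration by parts in $s$ therefore gives
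\begin{equation}\label{eq: resolvent}
[L^{\pm}_{j,\varepsilon}v]_t=[L_jv]_t+\sum_r\tau\big(v(t\mp i\varepsilon-g)^{-1}a_{j,r}\big)\,[a'_{j,r}]_t.
\end{equation}
Fix a sequence $\varepsilon\to0$ along which $L^\pm_{j,\varepsilon}$ converges weakly to some $L_j^\pm\in\cC_j$, for both signs and all $j$. The operators $L_j^\pm$ commute with every $U_s$, and hence with $\rho(B)$.

Our first use of these operators is to show that $[1]_t$ satisfies no relations except the obvious one.

\begin{lemma}\label{lem: annihilator}
For $\mu$-almost every $t$, we have $\{h\in\cA:[h]_t=0\}=\cA(g-t)$.
\end{lemma}

\begin{proof}
The inclusion $\supseteq$ is clear. In each bounded degree, both sides are subspaces that depend measurably on $t$. So if the lemma fails, there are a set $E$ with $\mu(E)>0$, polynomials $h_1,\dots,h_N$, and $\beta_1,\dots,\beta_N\in B$ supported on $E$, such that
\[
\sum_kh_k\beta_k=0,\qquad h^t:=\sum_k\beta_k(t)h_k\notin\cA(g-t)\quad(t\in E).
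\]
Choose $j$ such that some monomial of degree $m$ in $g$ ends with $x_j$, and drop this index. Put $\omega_t(h)=\ip{[h]_t,[1]_t}$, and define the polynomials
\[
\alpha_t=(\id\otimes\omega_t)\partial g,\qquad\gamma_t=(\id\otimes\omega_t)\partial h^t.
\]
Since $\omega_t(1)=1$, the polynomial $\alpha_t$ is nonzero and has degree $m-1$.

Let $I$ be an open interval with rational endpoints. Let $e\in M$ be the largest projection with $1_I(g)a_re=0$ for all $r$, so that $\tau(1-e)=O(\mu(I))$. For $c\in eM$, the operator $(t-i\varepsilon-g)^{-1}a_rc$ converges in norm to $(t-g)^{-1}a_rc$, locally uniformly for $t\in I$. By \eqref{eq: resolvent} and \eqref{eq: Leibniz}, for almost every $t\in I$,
\[
[L^+(ch_k)]_t=[(Lc)h_k]_t+\sum\tau(h_{k(1)}c)[h_{k(2)}]_t+\sum_r\tau\big(h_k(t-g)^{-1}a_rc\big)[a'_r]_t.
\]
Multiply by $\beta_k(t)$ and sum over $k$. The left-hand side and the first term on the right both sum to zero, because $\sum_kh_k\beta_k=0$ and $L^+$ commutes with $\rho(B)$. Pairing what remains with $[1]_t$ gives
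\[
\tau\big((\gamma_t+h^t(t-g)^{-1}\alpha_t)\,c\big)=0.
\]
Letting $c$ run over a countable $\norm{\cdot}_2$-dense subset of $eM$, we get $(\gamma_t+h^t(t-g)^{-1}\alpha_t)e=0$ for almost every $t\in I$. As $I$ shrinks to $t$, we have $\tau(e)\to1$. Therefore $\gamma_t=h^t(g-t)^{-1}\alpha_t$ as affiliated operators, for almost every $t$.

This says that the matrix on the left below has zero Schur complement. By Theorem \ref{thm: MSY}, it factors over $\cA$:
\[
\begin{pmatrix}g-t&\alpha_t\\h^t&\gamma_t\end{pmatrix}=\begin{pmatrix}p_1\\p_2\end{pmatrix}\begin{pmatrix}p_3&p_4\end{pmatrix}.
\]
Since $\alpha_t=p_1p_4$, we have $\deg p_1<m$. For almost every $t$, the polynomial $g-t=p_1p_3$ is irreducible by Theorem \ref{thm: Bertini}, so $p_1$ is a scalar. Hence $h^t=p_2p_3\in\cA(g-t)$, a contradiction.
\end{proof}

In particular, linearly independent polynomials of degree less than $m$ have linearly independent fibers almost everywhere.

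We can now define the axis. Let $V$ be the linear span of all the $a_{j,r}^*$. It consists of polynomials of degree less than $m$. It also contains $1$, as one sees by applying $\partial_j$ to the first letter of a monomial of top degree in $g$. Let $\cF\subseteq L^2$ be the closure of $\operatorname{span}VB$, and let $f$ be the projection onto $\cF$. Then $f$ belongs to the type I algebra $\ip{M,e_B}=\rho(B)'$ and has finite trace $\Tr(f)=\dim V$. Moreover,
\[
\cF^\perp=\{v\in L^2:E_B(a_{j,r}v)=0\text{ for all }j,r\}.
\]
The commutator $[L_j,\rho(g)]$ vanishes on the right $B$-module $\cF^\perp$. Hence
\begin{equation}\label{eq: off axis}
L_j(v\beta)=(L_jv)\beta\qquad(v\in\cF^\perp,\ \beta\in B).
\end{equation}

\begin{lemma}\label{lem: stabilizer}
The subspace $M\cap\cF^\perp$ is dense in $\cF^\perp$. If $u\in M$ and $\rho(u)$ commutes with $f$, then $u\in B$.
\end{lemma}

\begin{proof}
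For a basis $(p_k)$ of $V$, the Gram matrix $G=(E_B(p_k^*p_l))$ is invertible almost everywhere. If $e\in B$ is a projection on which $G^{-1}$ is bounded and $v\in M$, then
\[
f(ve)=\sum_{k,l}p_k\,(G^{-1}e)_{kl}\,E_B(p_l^*v)\in M.
\]
The vectors $(1-f)(ve)$ are dense in $\cF^\perp$, which proves the first claim.

The elements $u\in M$ for which $\rho(u)$ commutes with $f$ form a von Neumann algebra $P\supseteq B$. Since $1\in\cF$, we have $L^2(P)\subseteq\cF$. Thus $L^2(P)$ is a $B$-$B$-bimodule whose fiber at $t$ is contained in the finite-dimensional space $[V]_t$. This fiber is spanned by eigenvectors of $g$. Each eigenvector has the form $[h]_t$ with $\deg h<m$ and $[(g-s)h]_t=0$ for some $s$. By Lemma \ref{lem: annihilator}, $(g-s)h\in\cA(g-t)$, so $h$ is a scalar by Lemma \ref{lem: Euclid}. Therefore almost every fiber of $L^2(P)$ equals $\C[1]_t$, and $P=B$.
\end{proof}

The following converse to \eqref{eq: off axis} expresses the fact that the axis has two distinct ends. It lets us recover $\cF$ from any diffuse subalgebra of $B$.

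\begin{proposition}\label{prop: two ends}
Let $y\in B$ be a Haar unitary, $a\in M$ and $w_1,\dots,w_d\in L^2$. If $\norm{L_j(ay^n)-w_jy^n}_2\to0$ as $|n|\to\infty$ for every $j$, then $a\in\cF^\perp$.
\end{proposition}

\begin{proof}
Proposition \ref{prop: averaging} gives $L_j^+a=w_j=L_j^-a$. Fix $j$, put $\beta_r=E_B(a_{j,r}a)$, and let $P_\varepsilon$ denote the Poisson integral on the real line. By \eqref{eq: resolvent},
\[
[(L^+_{j,\varepsilon}-L^-_{j,\varepsilon})a]_t=2\pi i\sum_rP_\varepsilon(\beta_r\mu)(t)\,[a'_{j,r}]_t.
\]
We use the classical Fatou theorems. For $\mu$-almost every $t$, the function $P_\varepsilon\mu(t)$ has a limit $\varrho(t)\in(0,\infty]$, and $P_\varepsilon(\beta_r\mu)(t)/P_\varepsilon\mu(t)\to\beta_r(t)$.

Let $E$ be the set where some $\beta_r$ is nonzero. By Lemma \ref{lem: annihilator}, the vector $\zeta_t=\sum_r\beta_r(t)[a'_{j,r}]_t$ is nonzero almost everywhere on $E$. The vectors $(L^+_{j,\varepsilon}-L^-_{j,\varepsilon})a$ are bounded in $L^2$, so Fatou's lemma gives $\varrho<\infty$ almost everywhere on $E$. Their fibers over $E$ therefore converge to $2\pi i\varrho(t)\zeta_t\neq0$. Since the weak limit $(L_j^+-L_j^-)a$ is zero, we conclude that $\mu(E)=0$.
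\end{proof}

\begin{corollary}\label{cor: commutant}
If $y\in B$ is a Haar unitary, then $\{y\}'\cap M=B$.
\end{corollary}

\begin{proof}
Let $u\in M$ commute with $y$, and let $a\in M\cap\cF^\perp$. By \eqref{eq: asymptotic commutation} and \eqref{eq: off axis},
\[
L_j(auy^n)=L_j(ay^n)u+o(1)=(L_ja)u\,y^n+o(1)
\]
in $L^2$. So $au\in\cF^\perp$ by Proposition \ref{prop: two ends}. The same applies to $u^*$, and Lemma \ref{lem: stabilizer} gives $u\in B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: polynomials}]
Let $Q\subseteq M$ be amenable with $Q\cap B$ diffuse, and choose a Haar unitary $y\in Q\cap B$. By Corollary \ref{cor: commutant}, the center $Z(Q)$ is contained in $B$. It suffices to show that $Q$ is of type I. Indeed, $Z(Q)$ is then diffuse, so it contains a Haar unitary $y'\in B$, and $Q\subseteq\{y'\}'\cap M=B$.

By Connes' theorem \cite{Con76}, $Q$ is generated by an increasing sequence of finite-dimensional subalgebras. Averaging over their unitary groups and taking a weak limit, we obtain $\widetilde L_j\in\cC_j$ commuting with $\rho(Q)$. Put $S_j=L_j-\widetilde L_j$. By \eqref{eq: off axis} and Proposition \ref{prop: averaging}, $S_j$ vanishes on $M\cap\cF^\perp$, and hence on $\cF^\perp$. Since $S_j^*=-S_j$ by Corollary \ref{cor: L4}, the range of $S_j$ lies in $\cF$.

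Let $z\in Z(Q)$ be a nonzero projection. Then $z\notin\cF^\perp$, because $1\in\cF$. Apply Proposition \ref{prop: two ends} with $w_j=\widetilde L_jz$. It shows that for some $j$ and some $\delta>0$, the vectors
\[
\zeta_n=S_j(zy^n)=L_j(zy^n)-(\widetilde L_jz)y^n
\]
satisfy $\norm{\zeta_n}_2\ge\delta$ along a sequence with $|n|\to\infty$. We restrict to this sequence. By \eqref{eq: asymptotic commutation},
\[
\norm{S_j(zy^nu)-\zeta_nu}_2\to0\qquad(u\in Q).
\]
Taking $u=z$ shows that $\norm{\zeta_n-\zeta_nz}_2\to0$. As $S_j(zy^nu)\in\cF$, it follows that $\liminf_n\norm{f(\zeta_nu)}_2\ge\delta$ for every unitary $u$ of $Qz$.

The vectors $\zeta_n$ are bounded in $L^4$ by Corollary \ref{cor: L4}. So there is a sequence $\eta_n\in M$, bounded in operator norm, with $\norm{\eta_n-\zeta_n}_2\le\delta/2$. Let $X$ be a weak cluster point of the positive operators $\lambda(\eta_nz)^*f\lambda(\eta_nz)\in z\ip{M,e_B}z$. Then
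\[
\Tr(X)<\infty,\qquad\ip{Xu,u}\ge\delta^2/4\quad\text{for every unitary $u$ of $Qz$}.
\]
We finish with Popa's convexity argument \cite{Pop06}. Consider the weakly closed convex hull of the operators $\lambda(u)^*X\lambda(u)$, for unitaries $u$ of $Qz$. Its unique element $X_0$ of minimal $\norm{\cdot}_{2,\Tr}$ commutes with $Qz$, and $\ip{X_0z,z}\ge\delta^2/4$. Hence $X_0$ has a nonzero spectral projection $e\le z$ of finite trace, and $e$ commutes with $Q$. The algebra $Qe$ is contained in the finite type I algebra $e\ip{M,e_B}e$, so it is of type I. Thus $Qz$ has a nonzero type I summand. Since $z$ was arbitrary, $Q$ is of type I.

Finally, let $b$ be a non-constant self-adjoint polynomial with root $g$. Then $\W(b)$ is a diffuse subalgebra of $\W(g)$. Hence every amenable subalgebra containing $b$ is contained in $\W(g)$.
\end{proof}

\section{Proof of Theorem \ref{thm: subspaces} on $q$-Gaussian subalgebras}\label{sec: subspaces}

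Let $M=\Gamma_q(H)$ and $N=\Gamma_q(K)$, and identify $L^2(M)$ with the $q$-Fock space. We write $z_n$ for the component of degree $n$ of a vector $z$, and $\cA_K$ for the algebra of polynomials in the $x(h)$ with $h\in K$.

For $h_1,\dots,h_n\in H$, let $W\in M$ be the element corresponding to $h_1\otimes\dots\otimes h_n$. The Wick formula \cite[Proposition 2.7]{BKS97} reads
\begin{equation}\label{eq: Wick}
W=\sum_{I}q^{\iota(I)}\,\ell(h_{i_1})\cdots\ell(h_{i_k})\,\ell(h_{j_1})^*\cdots\ell(h_{j_{n-k}})^*.
\end{equation}
Here $I=\{i_1<\dots<i_k\}$ ranges over the subsets of $\{1,\dots,n\}$, its complement is $\{j_1<\dots<j_{n-k}\}$, and $\iota(I)$ counts the pairs with $i_a>j_b$.

We also recall Bo\.zejko's estimates \cite{Boz99}; see also \cite{Nou04}. Let $z\in\cA_K$ be homogeneous of degree $n$. The terms of its Wick expansion with $k$ creation operators can be regrouped as $\sum c_{\alpha\beta}\ell(e_\alpha)\ell(e_\beta)^*$. The families $(e_\alpha)$ and $(e_\beta)$ are orthonormal in the $q$-tensor powers of $K$ of degrees $k$ and $n-k$. Moreover, $\norm{(c_{\alpha\beta})}\le C_q\norm z_2$, and the rows $(\ell(e_\alpha))$ and $(\ell(e_\beta))$ have norm at most $C_q$. The same estimates for $K=H$ give $\norm{v_n}\le C_q^3(n+1)\norm{v}_2$ for all $v\in L^2(M)$.

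\begin{lemma}\label{lem: q mixing}
Let $e\in K^\perp$ be a unit vector, $a\in\cA_K$, and $T=\ell(e)^*a$. If $y\in N$ is a Haar unitary, then $\norm{Ty^nT^*}\to0$ as $|n|\to\infty$.
\end{lemma}

\begin{proof}
For $h\in K$ we have $\ell(e)^*\ell(h)=q\,\ell(h)\ell(e)^*$. So for homogeneous $z\in\cA_K$ of degree $k$, the operator $\ell(e)^*z\ell(e)$ is obtained from the Wick expansion of $z$ by inserting $q^k\ell(e)^*\ell(e)$ between the creation and annihilation operators. Therefore
\[
\norm{\ell(e)^*z\ell(e)}\le C_q'\sum_{k\ge0}(k+1)|q|^k\norm{z_k}_2.
\]
This extends to all $z\in N$ by Kaplansky density.

For fixed $k$, the map $v\mapsto E_{\W(y)}(v_k)$ is bounded from $L^2(M)$ to the abelian algebra $\W(y)$, so it is Hilbert--Schmidt as a map into $L^2(\W(y))$. Hence $\norm{(y^n)_k}_2\to0$. Since $a$ is a polynomial, also $\norm{(ay^na^*)_k}_2\to0$ for every $k$. Dominated convergence finishes the proof.
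\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: subspaces}]
Let $Q\subseteq M$ be amenable, and let $y\in Q\cap N$ be a Haar unitary. Choose a $Q$-central state $\varphi$ on $B(L^2(M))$ that extends $\tau$, and let $\eta$ be its GNS vector. For $T$ as in Lemma \ref{lem: q mixing},
\[
\varphi(T^*T)\le\frac1J\Big\|\sum_{k=1}^Jy^kT^*Ty^{-k}\Big\|=\frac1J\Big\|\big(Ty^{l-k}T^*\big)_{k,l=1}^J\Big\|\le\frac1J\sum_{|n|<J}\norm{Ty^nT^*}.
\]
The right-hand side tends to $0$ as $J\to\infty$. By centrality, $\varphi(u^*T^*Tu)=0$ for all unitaries $u\in Q$. Thus $\ell(e)^*a$ annihilates $Q\eta$ for all $e\in K^\perp$ and $a\in\cA_K$.

We claim that $\ell(e)^*\ell(h_1)^*\cdots\ell(h_n)^*$ annihilates $Q\eta$ whenever $h_1,\dots,h_n\in K$. Argue by induction on $n$, taking $a=W$ as in \eqref{eq: Wick}. In each term with $I\ne\emptyset$, the operator $\ell(e)^*$ commutes past the creation operators up to a power of $q$, and the induction hypothesis applies. The only remaining term is the one in the claim. It follows that $Q\eta$ is annihilated by every product of annihilation operators whose letters lie in $K\cup K^\perp$, provided that at least one letter lies in $K^\perp$.

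Now let $W$ be a Wick word with letters in $K\cup K^\perp$, at least one of them in $K^\perp$, and let $u\in Q$. In $\tau(u^*W)=\ip{W\eta,u\eta}$, each term of \eqref{eq: Wick} applies a product of this kind either to $\eta$ or to $u\eta$. Hence $\tau(u^*W)=0$. These words span a dense subspace of $L^2(M)\ominus L^2(N)$, so $u\in N$.
\end{proof}

\end{document}
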